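\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{step}{Step}
\newcommand{\HH}{\mathbb{H}^{2}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PSL}{\mathrm{PSL}_{2}}
\newcommand{\Or}{\mathrm{Or}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\sg}{\mathrm{sg}}

\begin{document}
\title[Simplicial volume of manifolds covered by $(\HH)^n$]{The simplicial volume of closed manifolds covered by $(\HH)^{n}$ and by other symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Gromov norm of the volume form of $(\HH)^n$ is $1/n!$ up to an explicit exponential factor, and that it is at most $\pi^3/5$ for $n=3$. More generally, we determine the simplicial volume of every closed locally symmetric $d$-manifold of noncompact type without local factor $\mathrm{SL}_3\RR/\mathrm{SO}(3)$ up to a factor $C^d$, where $C$ is an absolute constant.
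\end{abstract}
\maketitle

\section{Introduction}

We determine the order of growth of the Gromov norm of the volume form on a product of $n$ hyperbolic planes of curvature $-1$.

\begin{maintheorem}
Let $\omega_n\in H^{2n}_c((\PSL\RR)^n,\RR)$ be the class of the Riemannian volume form of $(\HH)^n$. For every $n\geq1$,
\[
2^n\sqrt{\frac{2n+1}{(2n)!}}\;\leq\;\|\omega_n\|_\infty\;\leq\;
\Big(\frac{8\pi}{\sqrt{27}}\Big)^{n}\frac{(2n+1)^{n+1/2}}{(2n)!}.
\]
In particular,
\[
1\leq\big(n!\,\|\omega_n\|_\infty\big)^{1/n}\leq\frac{4\pi e}{\sqrt{27}}+o(1),
\]
where $4\pi e/\sqrt{27}<6.58$. Moreover, $\|\omega_3\|_\infty\leq\pi^3/5$.
\end{maintheorem}

One has $\|\omega_1\|_\infty=\pi$, and Bucher-Karlsson \cite{Bu08a} proved that $\|\omega_2\|_\infty=2\pi^2/3$. For three factors, Meng \cite{Me21} obtained the upper bound $11\pi^3/45$ by computer. Our bound $\pi^3/5$ is proved by hand. We do not obtain the exact value of the norm for any $n\geq3$.

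The simplicial volume $\|M\|$ of a closed oriented manifold is the infimum of the $\ell^1$-norms of its real fundamental cycles \cite{Gr82}. If $M$ is covered by a symmetric space $X$ of noncompact type, with volume class $\omega_X\in H^*_c(\mathrm{Isom}_0(X),\RR)$, then by \cite[Theorem 2]{Bu08b}
\begin{equation}\label{eq:prop}
\|M\|=\Vol(M)/\|\omega_X\|_\infty .
\end{equation}
So the Main Theorem estimates $\|M\|$ for all closed quotients of $(\HH)^n$, irreducible or not. For products it reads as follows.

\begin{corollary}\label{cor:surfaces}
For closed oriented surfaces, $\|\Sigma_1\times\dots\times\Sigma_n\|=c_n\prod_i\|\Sigma_i\|$, where
\[
c_3\geq5\qquad\text{and}\qquad
\Big(\frac{\sqrt{27}}{4e}-o(1)\Big)^n n!\;\leq\; c_n\;\leq\;\pi^n\,n!.
\]
\end{corollary}

\begin{proof}
A sphere or torus factor makes both sides zero. For hyperbolic surfaces, \eqref{eq:prop} gives the equality with $c_n=\pi^n/\|\omega_n\|_\infty$.
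\end{proof}

Gromov's product inequalities give $1\leq c_n\leq(2n)!/2^n$. The results of \cite{Bu08a,Bu09,Me21} improve these bounds by exponential factors, which leaves a gap of order $(n!)^2$; see also \cite[Remark 5.3]{BG11}. Corollary \ref{cor:surfaces} reduces the gap to an exponential.

The upper bounds of \cite{Bu08a} and \cite{Me21} come from computing the sup norm of
\[
\Theta_n=\mathrm{Alt}(\Or_1\cup\dots\cup\Or_n),
\]
the alternated product of the orientation cocycles of the $n$ boundary circles, which represents $\omega_n/\pi^n$. This cocycle has minimal norm in its class for $n\leq2$. It does not for $n=3$, since $\|\Theta_3\|_\infty=11/45>1/5$. For large $n$ it does not even have the right order of magnitude.

\begin{proposition}\label{prop:theta}
$\limsup_{n\to\infty}\,(n!\,\|\Theta_n\|_\infty)^{1/n}=\infty$.
\end{proposition}

We therefore build a different cocycle, using the Farey tessellation. Merlin \cite{Mer16} studies the minimal entropy of these manifolds through a differential form attached to $\Theta_n$. We use nothing from that work: a comass bound for this form bounds $\|\Theta_n\|_\infty$ itself, so by Proposition \ref{prop:theta} it cannot give the order $1/n!$.

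Our method extends to other symmetric spaces. Let $X$ have dimension $d$ and volume entropy $h$, and let its irreducible factors have dimensions $d_k$ and entropies $h_k$. Call the metric \emph{balanced} if $h_k^2/d_k$ is independent of $k$. The common value is then $h^2/d$, because $h^2=\sum h_k^2$. One can always balance the metric by rescaling the factors. The space $(\HH)^n$ is balanced, with $h=\sqrt n$.

\begin{theorem}\label{thm:sym}
There is an absolute constant $C$ with the following property. If $X$ is a symmetric space of noncompact type with a balanced metric and without factor $\mathrm{SL}_3\RR/\mathrm{SO}(3)$, then
\[
h^{-d}\leq\|\omega_X\|_\infty\leq C^d\,h^{-d}.
\]
\end{theorem}

Finiteness of $\|\omega_X\|_\infty$ is due to Lafont and Schmidt \cite{LS06}, building on Connell and Farb \cite{CF03}. It also holds for the excluded factor \cite{Bu07}, which our argument does not cover. The lower bound holds for every $X$, since it is a case of the following inequality.

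\begin{theorem}\label{thm:ent}
Let $M$ be a closed, connected, oriented Riemannian manifold of dimension $d$ and volume entropy $h$. Then
\[
\|M\|\leq\sqrt{\frac{d!}{(d+1)\,d^d}}\;h^d\,\Vol(M)\leq h^d\,\Vol(M).
\]
\end{theorem}

Inequalities of this kind go back to Gromov \cite{Gr82}. The work of Besson, Courtois and Gallot \cite{BCG91} gives the constant $d!/d^{d/2}$, which is larger than ours by the factor $\sqrt{(d+1)!}$. Theorem \ref{thm:sym} shows that our constant is optimal up to an exponential factor. Together with \eqref{eq:prop}, the two theorems give the minimal entropy inequality up to a factor independent of the dimension.

\begin{corollary}
Let $(M,g_0)$ be a closed oriented manifold covered by a space $X$ as in Theorem \ref{thm:sym}. Every Riemannian metric $g$ on $M$ satisfies
\[
h(g)\,\Vol(M,g)^{1/d}\geq C^{-1}\,h(g_0)\,\Vol(M,g_0)^{1/d}.
\]
\end{corollary}

In Section \ref{sec:form} we construct the new cocycle and prove the upper bound of the Main Theorem. Section \ref{sec:lower} contains Theorem \ref{thm:ent} and the lower bound. In Section \ref{sec:theta} we study $\Theta_n$, proving the bound for $n=3$ and Proposition \ref{prop:theta}. Theorem \ref{thm:sym} is proved in Section \ref{sec:sym}.

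\section{The volume form $\omega_n$ as a simplicial form}\label{sec:form}

Let $t_0,\dots,t_m$ be the barycentric coordinates on $\Delta^m$. A \emph{simplicial $q$-form} $\beta$ on a discrete group $\Gamma$ assigns a smooth $q$-form $\beta(\gamma_0,\dots,\gamma_m)$ on $\Delta^m$ to every tuple in $\Gamma^{m+1}$, for all $m$. The assignment must be invariant under left translation, and restricting to the face $t_i=0$ must correspond to omitting $\gamma_i$. Set
\[
I(\beta)(\gamma_0,\dots,\gamma_q)=\int_{\Delta^q}\beta(\gamma_0,\dots,\gamma_q).
\]
By the simplicial de Rham theorem \cite[Chapter 2]{Du78}, $I$ induces a ring isomorphism from the cohomology of simplicial forms onto $H^*(\Gamma,\RR)$.

Let $X=X_1\times\dots\times X_n$ have dimension $d$. Choose closed oriented quotients $M_k=\Gamma_k\backslash X_k$, which exist by \cite{Bo63}, and put $M=\prod M_k$ and $\Gamma=\prod\Gamma_k$. If a cocycle $c$ on $\Gamma$ represents the volume class of $M$, then $\Vol(M)\leq\|c\|_\infty\|M\|$. By \eqref{eq:prop},
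\begin{equation}\label{eq:cocycle}
\|\omega_X\|_\infty\leq\|c\|_\infty .
\end{equation}
If $\beta_k$ is a closed simplicial form on $\Gamma_k$ and $I(\beta_k)$ represents the volume class of $M_k$, we may take $c=I(\beta_1\wedge\dots\wedge\beta_n)$.

To estimate this cocycle, attach to each interior point $s$ of $\Delta^m$ the Euclidean norm
\[
|\tau|_s^2=\sum_i\tau_i^2/s_i
\]
on the tangent space $\{\sum\tau_i=0\}$. Its volume element is $(s_0\cdots s_m)^{-1/2}dt_1\cdots dt_m$. The dual inner product of $\sum a_i\,dt_i$ and $\sum a_i'\,dt_i$ is the covariance of $a$ and $a'$ for the probability vector $s$.

The \emph{mass} $\|\psi\|_s$ of a $q$-covector is the infimum of $\sum|\psi_j|_s$ over all ways of writing $\psi=\sum\psi_j$ with $\psi_j$ decomposable. It is a norm, and it is submultiplicative for the wedge product by Hadamard's inequality. Hence at every $t\in\Delta^d$, and for every choice of $s$,
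\begin{equation}\label{eq:mass}
|\beta_1\wedge\dots\wedge\beta_n|\leq\prod_{k=1}^n\|\beta_k(t)\|_s\cdot\frac{dt_1\cdots dt_d}{\sqrt{s_0\cdots s_d}} .
\end{equation}
Here and below $\beta(t)$ denotes the value at $t$ of the form attached to an arbitrary tuple.

\subsection*{The volume form in $\HH$}
Let $\Or:(S^1)^3\to\{0,\pm1\}$ be the orientation cocycle, which vanishes when two arguments coincide. Fix $\xi\in S^1$ and put $\Or_\xi(g_0,g_1,g_2)=\Or(g_0\xi,g_1\xi,g_2\xi)$. The area class is represented by $\pi\Or_\xi$; see \cite[Section 2]{Bu08a}.

\begin{proposition}\label{prop:farey}
For every $\varepsilon>0$ there is a closed simplicial $2$-form $\beta$ on the abstract group $\PSL\RR$ such that $I(\beta)=\pi\Or_\xi$ and
\[
\|\beta(t)\|_s\leq\frac{(8+\varepsilon)\pi}{\sqrt{27}}\qquad\text{for all $t$ and $s$.}
\]
\end{proposition}

\begin{proof}
In the triangle $\{p,q,r\geq0,\ p+q+r=1\}$, the region where $p,q,r<1/2$ has area $1/8$ for $dp\,dq$. Choose a smooth symmetric function $\rho$ with compact support in this region, such that $0\leq\rho\leq8+\varepsilon$ and $\int\rho\,dp\,dq=1$.

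The Farey tessellation of $\HH$ by ideal triangles is invariant under $\Lambda=\PSL\mathbb Z$. Its dual graph is a trivalent tree, and each irrational point of $S^1=\RR\cup\{\infty\}$ determines an end of this tree. Let $z_0,\dots,z_m$ be irrational points. The vertices of a Farey triangle $T$ cut the circle into three arcs. Let $p_T,q_T,r_T$ be the sums of the $t_i$ over the points $z_i$ in these arcs, the arcs being taken in positive cyclic order. Define
\[
\beta_0(z_0,\dots,z_m)=\sum_T\rho(p_T,q_T,r_T)\,dp_T\wedge dq_T .
\]
The summand does not depend on which arc is listed first. It vanishes unless $T$ separates three of the points, that is, has one of them in each arc. Three distinct ends of a tree have a unique median, so a triple of distinct points is separated by exactly one triangle. Thus the sum is finite.

The forms $\beta_0$ are closed, $\Lambda$-invariant and compatible with faces. For a triple of distinct points and its separating triangle, $(p_T,q_T,r_T)$ is a permutation of $(t_0,t_1,t_2)$ of sign $\Or(z_0,z_1,z_2)$. Therefore $\int_{\Delta^2}\beta_0=\Or$.

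At a given $t$, at most one summand is nonzero. Indeed, if $T\neq T'$, then the arc of $T$ facing $T'$ and the arc of $T'$ facing $T$ together contain all the $z_i$. One of these two arcs has weight at least $1/2$, and the corresponding summand vanishes. Furthermore, if $p,q,r$ are the values of $p_T,q_T,r_T$ at $s$, then
\[
|dp_T\wedge dq_T|_s^2=\det\begin{pmatrix}p(1-p)&-pq\\-pq&q(1-q)\end{pmatrix}=pqr\leq\frac1{27}.
\]
Hence $\|\beta_0(t)\|_s\leq(8+\varepsilon)/\sqrt{27}$.

Finally, average over the invariant probability measure on $\Lambda\backslash\PSL\RR$:
\[
\beta(g_0,\dots,g_m)=\pi\int_{\Lambda\backslash\PSL\RR}\beta_0(gg_0\xi,\dots,gg_m\xi)\,dg .
\]
The integrand is defined for almost every $g$, is measurable, and takes finitely many values. So $\beta$ is smooth, and it has all the required properties.
\end{proof}

\subsection*{The volume form in $(\HH)^n$}

\begin{proof}[Proof of the upper bound in the Main Theorem]
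Use the form of Proposition \ref{prop:farey} on each factor, and let $s$ in \eqref{eq:mass} be the barycenter of $\Delta^{2n}$. Since $\int_{\Delta^{2n}}dt_1\cdots dt_{2n}=1/(2n)!$, we get
\[
\|I(\beta_1\wedge\dots\wedge\beta_n)\|_\infty\leq\Big(\frac{(8+\varepsilon)\pi}{\sqrt{27}}\Big)^n\frac{(2n+1)^{n+1/2}}{(2n)!}.
\]
Apply \eqref{eq:cocycle} and let $\varepsilon\to0$. The asymptotic form of the bound follows from Stirling's formula.
\end{proof}

\section{The lower bound}\label{sec:lower}

We use Gromov's smoothing method \cite{Gr82}, and estimate the resulting determinant by its second moment. If $u_0,\dots,u_d$ are independent random points with the same law and $\varphi_0,\dots,\varphi_d$ are square integrable functions, expanding the determinants gives the classical identity
\begin{equation}\label{eq:det}
\EE\big[\det(\varphi_j(u_i))^2\big]=(d+1)!\,\det\big(\EE[\varphi_i\varphi_j]\big).
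\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:ent}]
Let $\Gamma=\pi_1(M)$. By Gromov's duality principle and mapping theorem \cite{Gr82}, $\|M\|$ is the supremum of $\langle c,[M]\rangle$ over alternating invariant cocycles $c:\Gamma^{d+1}\to[-1,1]$.

Let $(p_\gamma)_{\gamma\in\Gamma}$ be a smooth, locally finite, equivariant partition of unity on $\widetilde M$. For an alternating $q$-cochain $c$, put
\[
\Omega(c)=\sum_{\gamma_0,\dots,\gamma_q}c(\gamma_0,\dots,\gamma_q)\,p_{\gamma_0}\,dp_{\gamma_1}\wedge\dots\wedge dp_{\gamma_q}.
\]
Since $\sum p_\gamma=1$, we have $d\Omega(c)=\Omega(\delta c)$. So $\Omega$ is an equivariant cochain map to the de Rham complex of $\widetilde M$ extending the identity of $\RR$. It therefore induces the canonical map $H^*(\Gamma,\RR)\to H^*(M,\RR)$, and $\langle c,[M]\rangle=\int_M\Omega(c)$ for $c$ as in the first paragraph.

Fix an orthonormal frame $v_1,\dots,v_d$ at a point $x$. Choose $\gamma_0,\dots,\gamma_d$ independently with law $(p_\gamma(x))_\gamma$. Put $\varphi_0=1$ and $\varphi_j(\gamma)=dp_\gamma(v_j)/p_\gamma(x)$, noting that $dp_\gamma$ vanishes wherever $p_\gamma$ does. As $c$ is alternating,
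\[
\Omega(c)(v_1,\dots,v_d)=\frac1{d+1}\,\EE\big[c(\gamma_0,\dots,\gamma_d)\det(\varphi_j(\gamma_i))_{0\leq i,j\leq d}\big].
\]
The functions $\varphi_1,\dots,\varphi_d$ have mean zero, and the trace of their Gram matrix is $T=\sum|\nabla p_\gamma|^2/p_\gamma$. The Cauchy--Schwarz inequality, \eqref{eq:det} and the arithmetic-geometric mean inequality give
\begin{equation}\label{eq:trace}
|\Omega(c)(v_1,\dots,v_d)|\leq\sqrt{\frac{d!}{d+1}}\,\Big(\frac Td\Big)^{d/2}.
\end{equation}

It remains to choose the partition. Fix $a>h$ and $\varepsilon>0$. Let $\varrho$ be a smooth function on $\widetilde M$ with $|\nabla\varrho|\leq1+\varepsilon$ that differs by a bounded amount from the distance to a base point. Let $\chi:\RR\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For large $R$ set
\[
f=\chi(\varrho-R)\,e^{-a\varrho/2},\qquad f_\gamma=f\circ\gamma^{-1},\qquad p_\gamma=f_\gamma^2\Big/\sum_{\gamma'}f_{\gamma'}^2 .
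\]
Then $T$ is the variance of $2\nabla\log f_\gamma$, so
\[
T\leq4\sum|\nabla f_\gamma|^2\Big/\sum f_\gamma^2 .
\]
Because $a>h$, the series $\sum e^{-a\varrho\circ\gamma^{-1}}$ converges uniformly on a compact fundamental domain. Hence $\limsup_{R\to\infty}\sup T\leq a^2(1+\varepsilon)^2$. Integrate \eqref{eq:trace} over $M$, and let $R\to\infty$, then $\varepsilon\to0$ and $a\to h$.
\end{proof}

\begin{proof}[Proof of the lower bound in the Main Theorem]
Apply Theorem \ref{thm:ent} and \eqref{eq:prop} with $d=2n$ and $h^2=n$. The resulting bound is at least $1/n!$ because $(2n)!\leq4^n(n!)^2$.
\end{proof}

\section{The norm of $\Theta_n$}\label{sec:theta}

Cut each circle to identify it with $[0,1)$. For $z,z'\in(S^1)^n$, let $\sg_k(z,z')\in\{0,\pm1\}$ be the sign of the $k$-th coordinate of $z'-z$. Then
\[
\Or_k(z_0,z_1,z_2)=\sg_k(z_0,z_1)+\sg_k(z_1,z_2)+\sg_k(z_2,z_0).
\]
Expanding $\Or_1\cup\dots\cup\Or_n$ amounts to choosing one edge in each triangle $(2k-2,2k-1,2k)$. If two chosen edges meet, then at least two variables are missing from the term, and alternation kills it. There remain $2n+1$ terms, one for each missing variable, and they differ by even permutations. Thus
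\begin{equation}\label{eq:theta}
\Theta_n(z_0,\dots,z_{2n})=\frac1{(2n)!}\sum_{\sigma\in\mathrm{Sym}(2n+1)}\mathrm{sign}(\sigma)\prod_{k=1}^n\sg_k(z_{\sigma(2k-1)},z_{\sigma(2k)}).
\end{equation}
Equivalently, let $e_0,\dots,e_{2n}$ be a basis of $\RR^{2n+1}$ and put $S_k=\sum_{i<j}\sg_k(z_i,z_j)\,e_i\wedge e_j$. Then $2^{-n}(2n)!\,\Theta_n$ is the coefficient of $e_0\wedge\dots\wedge e_{2n}$ in $(\sum e_i)\wedge S_1\wedge\dots\wedge S_n$.

\subsection*{Three factors}
Call a tuple in $(S^1)^3$ \emph{generic} if its coordinates in each factor are distinct. A generic $6$-tuple $y$ determines three cyclic orders $A,B,C$ on $\{0,\dots,5\}$. We bound the oscillation of $z\mapsto\Theta_3(z,y)$.

In $\RR^6$ put $e_I=\sum_{i\in I}e_i$ and $e=e_0+\dots+e_5$. Cut $A$ to get a linear order, and let $S_A$ be the sum of the $e_i\wedge e_j$ with $i$ before $j$. Moving the cut past an arc $I$ changes $S_A$ by $-2e_I\wedge e$. Hence
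\[
e_i\wedge e\wedge S_A\wedge S_B=2g_i^{AB}\;e_0\wedge\dots\wedge e_5
\]
defines a vector $g^{AB}\in\RR^6$ that depends only on the cyclic orders. Its coordinates sum to zero. Write $g(I)=\sum_{i\in I}g_i$ and
\[
R(y)=\max_I|g^{BC}(I)|+\max_J|g^{AC}(J)|+\max_K|g^{AB}(K)|,
\]
where $I,J,K$ range over the arcs of $A,B,C$ respectively.

\begin{lemma}\label{lem:osc}
If $(z,y)$ and $(z',y)$ are generic, then
\[
|\Theta_3(z,y)-\Theta_3(z',y)|\leq2R(y)/45.
\]
\end{lemma}

\begin{proof}
Cut the three circles just before $z$, and let $e_*$ be the basis vector belonging to $z$. Then $S_1=e_*\wedge e+S_A$, and likewise for $S_2$ and $S_3$. Since $(e_*+e)\wedge e_*\wedge e=0$, the number $90\,\Theta_3(z,y)$ is the coefficient of $e_0\wedge\dots\wedge e_5$ in $S_A\wedge S_B\wedge S_C$. Replacing $z$ by $z'$ moves the cuts past arcs $I,J,K$. As $e\wedge e=0$, the coefficient changes by $-4\big(g^{BC}(I)+g^{AC}(J)+g^{AB}(K)\big)$.
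\end{proof}

\begin{lemma}\label{lem:nine}
For every generic $6$-tuple, $R(y)\leq9$.
\end{lemma}

\begin{proof}
We first compute $g^{AB}$ for $A=012345$. Delete $i$ and number the remaining labels by $\mathbb Z/5$ in increasing order. For $j=1,2$, let $w_j$ be the number of turns made by the closed path $0,j,2j,3j,4j,0$ when each step goes forward in $B$. Then
\begin{equation}\label{eq:winding}
g^{AB}_i=(-1)^i(w_2-w_1).
\end{equation}
Indeed, on these five labels $e\wedge S_A\wedge e_a\wedge e_{a+j}$ has coefficient $+1$ for $j=1$ and $-1$ for $j=2$, while the coefficients of the $e_a\wedge e_{a+j}$ in $S_B$ sum to $5-2w_j$.

View a cyclic order, up to reversal, as a hexagon in the complete graph on six vertices. Let $k(A,B)$ be the number of common edges of $A$ and $B$, and put $m(A,B)=\frac12\sum_i|g_i^{AB}|$. Then $|g^{AB}(I)|\leq m(A,B)$ for every subset $I$. The $60$ hexagons $B$ fall into twelve orbits under the dihedral group of $A$, and \eqref{eq:winding} gives the following table.
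\[
\begin{array}{c|c|c|l|c}
B&\text{orbit size}&k&g^{AB}&m\\ \hline
012345&1&6&(1,-1,1,-1,1,-1)&3\\
102345&6&4&(1,-1,0,0,0,0)&1\\
210345&3&4&(0,0,0,0,0,0)&0\\
103254&2&3&(-1,1,-1,1,-1,1)&3\\
103245&6&3&(0,0,0,0,-1,1)&1\\
120345&12&3&(1,0,0,-1,1,-1)&2\\
132045&6&2&(0,0,1,-1,-1,1)&2\\
102435&3&2&(0,0,-1,0,0,1)&1\\
103425&6&2&(1,-1,0,1,-1,0)&2\\
130245&6&1&(0,-1,1,0,-2,2)&3\\
130254&6&1&(-1,0,0,1,-2,2)&3\\
130425&3&0&(1,-2,1,1,-2,1)&4
\end{array}
\]

Suppose that $R(y)\geq10$. Then one of its three terms equals $4$. After renaming, $A=012345$ and $B=130425$ as hexagons, and $|g^{AB}(K)|=4$ for an arc $K$ of $C$. So $K$ or its complement is $\{1,4\}$, and $14$ is an edge of $C$. We also have
\begin{equation}\label{eq:six}
m(A,C)+m(B,C)\geq6.
\end{equation}

Only the edges $14$, $02$ and $35$ lie in neither $A$ nor $B$. Hence $C\neq A,B$ and $k(A,C)+k(B,C)\geq3$. By \eqref{eq:six} and the table, one of the pairs $(A,C)$, $(B,C)$ is of type $103254$ or of type $130425$. The permutation $(2\;3\;0\;5)$ exchanges the hexagons $A$ and $B$ and fixes $1$ and $4$. So we may assume that this pair is $(A,C)$.
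\begin{itemize}
\item In type $103254$, the hexagon $C$ consists of three edges of $A$ and the three long diagonals of $A$. It shares exactly $03$ and $25$ with $B$. Thus $m(A,C)=3$ and $m(B,C)\leq2$.
\item In type $130425$, the hexagon $C$ is $142035$ or $140253$. It shares exactly three edges with $B$. They are disjoint, which excludes the type $120345$ for $(B,C)$. The long diagonal $05$ of $B$ is not in $C$, which excludes the type $103254$. Thus $m(A,C)=4$ and $m(B,C)=1$.
\end{itemize}
Both cases contradict \eqref{eq:six}.
\end{proof}

\begin{proof}[Proof that $\|\omega_3\|_\infty\leq\pi^3/5$]
For generic $y$, let $b(y)$ be the mean of the largest and the smallest value of $\Theta_3(z,y)$, over those $z$ for which $(z,y)$ is generic. By Lemmas \ref{lem:osc} and \ref{lem:nine},
\[
|\Theta_3(z,y)-b(y)|\leq1/5 .
\]
Let $\underline z$ be a generic $7$-tuple, and let $\underline z^{\,i}$ be obtained from it by omitting $z_i$. Since $\Theta_3$ is alternating,
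\[
\Big(\Theta_3-\frac17\delta b\Big)(\underline z)=\frac17\sum_{i=0}^6(-1)^i\big(\Theta_3(z_i,\underline z^{\,i})-b(\underline z^{\,i})\big),
\]
which has absolute value at most $1/5$.

Both $b$ and $\Theta_3$ depend only on the three cyclic orders. Extend such functions to all tuples by breaking ties uniformly at random, independently in each factor, and taking the expectation. This extension commutes with $\delta$ and does not increase the sup norm. By \eqref{eq:theta} it reproduces $\Theta_3$. So $\Theta_3-\frac17\delta b$ is an invariant cocycle of norm at most $1/5$. Evaluating $\pi^3$ times this cocycle on an orbit gives a representative of the volume class, and \eqref{eq:cocycle} applies.
\end{proof}

This completes the proof of the Main Theorem.

\subsection*{Many factors}

\begin{proof}[Proof of Proposition \ref{prop:theta}]
Fix an integer $N\geq2$ and put $H=\sum_{a\leq N}1/a$. Let $m_1,\dots,m_n$ be the positive integers whose prime factors are at most $N$ and occur with exponents less than $\ell$. For all large $\ell$, the products $am_k$ with $1\leq a\leq N$ lie in a set $F'$ of $2n$ positive integers.

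Define an $n\times2n$ matrix $W$, with columns indexed by $F'$, by $W_{k,f}=1/a$ if $f=am_k$ for an integer $a\leq N$, and $W_{k,f}=0$ otherwise. The matrix $W/H$ has row sums $1$ and column sums at most $1$. Add $n$ equal rows to make it doubly stochastic. By the Egorychev--Falikman theorem \cite{Eg81}, the result has permanent at least $(2n)!/(2n)^{2n}\geq e^{-2n}$. Its expansion along the first $n$ rows has at most $4^n$ terms, and in each term the added rows contribute a factor at most $1$. So there is a set $F\subset F'$ of $n$ columns with
\[
\mathrm{per}(W_F)\geq\Big(\frac H{4e^2}\Big)^n .
\]

For $u\in\RR/\mathbb Z$ put $z(u)=(m_1u,\dots,m_nu)$. Let $\varphi_0=1$, and let $\varphi_1,\dots,\varphi_{2n}$ list the pairs $\sqrt2\cos2\pi fu$, $\sqrt2\sin2\pi fu$ for $f\in F$. For $i,j\geq1$, consider
\[
\iint\sg_k(z(u),z(u'))\,\varphi_i(u)\,\varphi_j(u')\,du\,du' .
\]
Conditioning on $m_ku$ and $m_ku'$ kills the frequencies not divisible by $m_k$. Direct integration then gives $1/(\pi a)$ if $(\varphi_i,\varphi_j)$ is the cosine-sine pair of a frequency $am_k$, the opposite value for the reversed pair, and $0$ otherwise.

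Let $u_0,\dots,u_{2n}$ be independent and uniform, and write $\Theta=\Theta_n(z(u_0),\dots,z(u_{2n}))$. When \eqref{eq:theta} is integrated against $\prod\varphi_i(u_i)$, only the permutations fixing $0$ contribute. Therefore
\[
\EE\big[\Theta\det(\varphi_j(u_i))\big]=(2n+1)!\;\EE\Big[\Theta\prod_i\varphi_i(u_i)\Big]\geq(2n+1)\Big(\frac2\pi\Big)^n\mathrm{per}(W_F).
\]
By \eqref{eq:det}, the left side is at most $\|\Theta_n\|_\infty\sqrt{(2n+1)!}$. Using $\sqrt{(2n)!}\leq2^nn!$, we obtain $(n!\,\|\Theta_n\|_\infty)^{1/n}\geq H/(4\pi e^2)$ for infinitely many $n$. Finally, $H\to\infty$ as $N\to\infty$.
\end{proof}

\section{The volume form of other symmetric spaces}\label{sec:sym}

In this section $C$ denotes an absolute constant, which may change from line to line. We need an analogue of Proposition \ref{prop:farey} for the other irreducible spaces.

\begin{proposition}\label{prop:irr}
Let $X\neq\mathrm{SL}_3\RR/\mathrm{SO}(3)$ be irreducible of noncompact type, of dimension $d$ and entropy $h$. Let $\Gamma<\mathrm{Isom}_0(X)$ be a torsion-free uniform lattice. There is a closed simplicial $d$-form $\beta$ on $\Gamma$ such that $I(\beta)$ represents the volume class and
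\[
\|\beta(t)\|_t\leq(C\sqrt d/h)^d
\]
at all interior points $t$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
The lower bound follows from Theorem \ref{thm:ent} and \eqref{eq:prop}. For the upper bound, apply Proposition \ref{prop:irr} to each factor and take $s=t$ in \eqref{eq:mass}. As the metric is balanced, \eqref{eq:cocycle} gives
\[
\|\omega_X\|_\infty\leq\Big(\frac{C\sqrt d}h\Big)^d\int_{\Delta^d}\frac{dt_1\cdots dt_d}{\sqrt{t_0\cdots t_d}} .
\]
The integral is half the volume of the unit sphere $S^d$, which is at most $(C/\sqrt d)^d$.
\end{proof}

We now prove Proposition \ref{prop:irr}. The statement is invariant under scaling, and for $\HH$ it follows from Proposition \ref{prop:farey}. So assume $X\neq\HH$. We use the barycenter method of Besson, Courtois and Gallot \cite{BCG95}, in the form of the straightening of \cite{LS06}. The idea of matching each small eigenvalue of the Hessian with two directions is due to Connell and Farb, and Hall's theorem is used for this purpose in the erratum to \cite{CF03} and in \cite{LW19}. What we add is a bound that is uniform in $X$.

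Write $X=G/K$ and $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Let $\mathfrak a\subset\mathfrak p$ be maximal abelian, of dimension $r$. Scale the metric so that the longest restricted root has length $1$, and extend it to $\mathfrak g$ using the Killing form and the Cartan involution. For $u\in\mathfrak p$, the operator $\mathrm{ad}\,u$ is then symmetric, of norm at most $|u|$.

List the positive roots with multiplicity as $\alpha_1,\dots,\alpha_{d-r}$. There are an orthonormal basis $(e_i)$ of $\mathfrak a^\perp\subset\mathfrak p$ and unit vectors $\xi_i\in\mathfrak k$ such that, for $v\in\mathfrak a$,
\[
[v,\xi_i]=\alpha_i(v)\,e_i .
\]
Squared root lengths lie in $\{1,\frac12,\frac13,\frac14\}$, so inner products of roots lie in $\frac1{24}\mathbb Z$. The sum of the simple roots along any path in the Dynkin diagram is a root. Hence $d-r\geq r(r+1)/2$, and in particular
\begin{equation}\label{eq:rank}
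r^2\leq2d,\qquad d^{\,r}\leq C^d .
\end{equation}

\begin{step}\label{step:b}
We have $h\leq d/\sqrt r$. There is $b\in\mathfrak a$ with
\[
|b|\leq2\sqrt r,\qquad\alpha_i(b)\geq\frac1{4d}\ \text{ for all }i,\qquad\prod_i\alpha_i(b)\geq C^{-d}.
\]
\end{step}

\begin{proof}
The Weyl group acts irreducibly on $\mathfrak a$. So for a unit vector $v$ we have $\sum\alpha_i(v)^2=\frac1r\sum|\alpha_i|^2\leq d/r$. Since $h=|\sum\alpha_i|$, the Cauchy--Schwarz inequality gives $h\leq d/\sqrt r$.

The mean of $\log|\alpha_i|$ over the sphere of radius $\sqrt r$ is bounded below by an absolute constant. Indeed, for $r\geq2$ a coordinate on this sphere has uniformly bounded density near $0$, and the case $r=1$ is trivial. So some $b_0$ on this sphere satisfies $\prod|\alpha_i(b_0)|\geq C^{-d}$, and we may take $b_0$ dominant. Every simple root $\alpha$ satisfies $\langle\alpha,\sum\alpha_i\rangle\geq|\alpha|^2\geq1/4$. Thus $b=b_0+\frac1d\sum\alpha_i$ has the required properties.
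\end{proof}

Let $D$ be the endomorphism of $\mathfrak p$ that vanishes on $\mathfrak a$ and satisfies $De_i=\alpha_i(b)e_i$. For a probability measure $\mu$ on $K$, define quadratic forms on $\mathfrak p$ by
\begin{align*}
Q_1(u)&=\int\langle D\,\Ad(k)^{-1}u,\Ad(k)^{-1}u\rangle\,d\mu(k),\\
Q_2(u)&=\int\langle u,\Ad(k)b\rangle^2\,d\mu(k).
\end{align*}

\begin{step}\label{step:bar}
There is a closed simplicial $d$-form $\beta$ on $\Gamma$, with $I(\beta)$ representing the volume class, such that at each interior point
\[
\|\beta(t)\|_t\leq(\det Q_2)^{1/2}/\det Q_1
\]
for some $\mu$ with $Q_1$ positive definite.
\end{step}

\begin{proof}
For $\theta$ in the Furstenberg boundary, let $B_\theta$ be the Busemann function in the direction $b$ of the chamber $\theta$, multiplied by $|b|$. If $\theta$ is the image of the positive chamber under $k\in K$, then at the base point $B_\theta$ has gradient $-\Ad(k)b$ and Hessian $\Ad(k)D\Ad(k)^{-1}$.

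For $p\in X$, let $\nu_p$ be the probability measure on the boundary that is invariant under the stabilizer of $p$. Put
\[
\Phi_p(x)=\int\big(B_\theta(x)-B_\theta(p)\big)\,d\nu_p(\theta).
\]
The Hessian of $\Phi_p$ is positive definite, because $\nu_p$ has full support and $\bigcap_k\Ad(k)\mathfrak a=0$. By symmetry $p$ is a critical point, so $\Phi_p$ is nonnegative and proper.

Given $\gamma_0,\dots,\gamma_m$, let $p_i$ be the image of the base point under $\gamma_i$, and let $x(t)$ be the unique minimum point of $\sum t_i\Phi_{p_i}$. The maps $x:\Delta^m\to X$ are smooth, equivariant and compatible with faces. So the pullbacks $\beta$ of the volume form make up a closed simplicial form, and $I(\beta)$ represents the volume class.

Move $x(t)$ to the base point, and let $\mu$ be a lift of $\sum t_i\nu_{p_i}$ to $K$. Differentiating the equation $\sum t_i\,d\Phi_{p_i}=0$ and applying the Cauchy--Schwarz inequality gives
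\[
|Q_1(dx(\tau),u)|=\Big|\sum_i\tau_i\int dB_\theta(u)\,d\nu_{p_i}(\theta)\Big|\leq|\tau|_t\,Q_2(u)^{1/2}.
\]
Thus $Q_1\circ dx=Q_2^{1/2}\circ L$ for a linear map $L$ of norm at most $1$. Since $\beta(t)$ is decomposable, the bound follows.
\end{proof}

Set $\eta=5^{-r}/(4r)$.

\begin{step}\label{step:hall}
Let $v_1,\dots,v_\ell\in\mathfrak a$ satisfy $|\sum c_jv_j|\geq|c|/2$ for all $c\in\RR^\ell$. Then one can assign to each $j$ two indices $i$ with $|\alpha_i(v_j)|\geq\eta$, in such a way that all $2\ell$ indices are distinct.
\end{step}

\begin{proof}
Let $J\subset\{1,\dots,\ell\}$ be nonempty. Let $V$ be the span of the roots $\alpha$ such that $|\alpha(v_j)|<\eta$ for all $j\in J$, and let $q$ be its codimension in $\mathfrak a$. By Hall's theorem it suffices to show that $q\geq|J|$ and that at least $2q$ of the $\alpha_i$ lie outside $V$.

Suppose that $q<|J|$. Then $V$ contains a unit vector $v=\sum_{j\in J}c_jv_j$, and $|c|\leq2$. Choose a basis of $V$ among the roots used to define it. Its Gram determinant is at least $24^{-r}$. The diagonal entries of the Gram matrix are at most $1$, so the product of all but one of its eigenvalues is at most $e$. Its least eigenvalue is therefore at least $24^{-r}/e$. Summing over the basis, we reach the contradiction
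\[
24^{-r}/e\leq\sum\alpha(v)^2\leq4r^2\eta^2=25^{-r}/4 .
\]

A subspace spanned by roots is conjugate under the Weyl group to one spanned by simple roots. So to count the roots outside $V$, we may assume that $V$ is obtained by deleting $q$ nodes from the Dynkin diagram. If $q<r$, then at least $q$ edges of this tree meet a deleted node. These edges and the deleted nodes give $2q$ positive roots outside $V$. If $q=r$, we need $d-r\geq2r$. For $r\geq3$ this follows from $d-r\geq r(r+1)/2$. For $r\leq2$ it fails only for $\HH$ and $\mathrm{SL}_3\RR/\mathrm{SO}(3)$.
\end{proof}

\begin{step}\label{step:jac}
For every $\mu$, we have $(\det Q_2)^{1/2}\leq C^d(r/d)^{d/2}\det Q_1$.
\end{step}

\begin{proof}
Put $\kappa=\eta^2/(16d^3)$. By \eqref{eq:rank}, both $\eta^{-r}$ and $\kappa^{-r}$ are at most $C^d$. Let $\lambda_1\leq\dots\leq\lambda_d$ be the eigenvalues of $Q_1$, with orthonormal eigenvectors $u_j$. Let $\ell\geq0$ be the number of eigenvalues smaller than $\kappa$.

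We treat the large eigenvalues first. The form $Q_1$ is an average of conjugates of $D$, and $\log\det$ is concave. So Step \ref{step:b} gives
\begin{equation}\label{eq:large}
2^d\prod_{j>\ell}\lambda_j\geq\det(Q_1+\kappa)\geq\det(D+\kappa)\geq\kappa^r\prod_i\alpha_i(b)\geq C^{-d}.
\end{equation}

Now consider the small ones. Since $\sum_{j\leq\ell}Q_1(u_j)\leq d\kappa$, the corresponding integrand is at most $d\kappa$ at some $k\in K$. After translating $\mu$ we may assume that $k=1$, so that $\langle Du_j,u_j\rangle\leq d\kappa$ for $j\leq\ell$. Let $v_j$ be the projection of $u_j$ to $\mathfrak a$. As $\alpha_i(b)\geq1/(4d)$,
\[
|u_j-v_j|\leq2d\sqrt\kappa=\frac{\eta}{2\sqrt d}.
\]
Hence $v_1,\dots,v_\ell$ satisfy the hypothesis of Step \ref{step:hall}. In particular $\ell\leq r$ and $2\ell\leq d-r$. For each index $i$ assigned to $j$, put
\[
w_i=[u_j,\xi_i]/\alpha_i(v_j).
\]
Then $|w_i-e_i|\leq1/(2\sqrt d)$. So the Gram determinant of these $2\ell$ vectors is at least $4^{-d}$.

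For $u\in\mathfrak p$ we have $|[u,b]|^2=\langle D^2u,u\rangle\leq2\sqrt r\,\langle Du,u\rangle$. Since $\mathrm{ad}\,u_j$ is symmetric, it follows that
\[
Q_2(w_i)\leq\eta^{-2}\int\big|[u_j,\Ad(k)b]\big|^2\,d\mu(k)\leq2\sqrt r\,\eta^{-2}\lambda_j .
\]
Complete the $w_i$ by an orthonormal basis of their orthogonal complement. Hadamard's inequality and $\mathrm{tr}\,Q_2=|b|^2\leq4r$ give
\[
\det Q_2\leq4^d\prod_{j\leq\ell}\big(2\sqrt r\,\eta^{-2}\lambda_j\big)^2\cdot\Big(\frac{4r}{d-2\ell}\Big)^{d-2\ell}.
\]
The last factor is at most $(4r/d)^d\,d^{2\ell}$. By \eqref{eq:rank},
\[
(\det Q_2)^{1/2}\leq C^d(r/d)^{d/2}\prod_{j\leq\ell}\lambda_j ,
\]
and \eqref{eq:large} finishes the proof.
\end{proof}

Steps \ref{step:bar} and \ref{step:jac} give $\|\beta(t)\|_t\leq C^d(r/d)^{d/2}$, and $\sqrt{r/d}\leq\sqrt d/h$ by Step \ref{step:b}. This proves Proposition \ref{prop:irr}, and with it Theorem \ref{thm:sym}.

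\end{document}
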